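# Hilbert expansion of the Boltzmann equation in general smooth domains with specular boundary condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify the compressible Euler limit of the Boltzmann equation with specular reflection in every smooth bounded domain of $\mathbb R^2$ or $\mathbb R^3$, convex or not. The result covers hard and soft cutoff potentials and every smooth Euler flow, with no restriction on the variation of its temperature. The expansion consists of an interior part, a viscous layer and a Knudsen layer. For Knudsen number $\varepsilon^2$, its remainder is $O(\varepsilon^{11/2})$ in $L^2$. The main observation is that the flat Knudsen layer at a specular wall is Lipschitz up to the grazing set, so that no geometric correction is needed. If the gas is initially in uniform equilibrium near the wall, the limit also holds for local Maxwellian data independent of $\varepsilon$.

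## 1. Introduction

### 1.1. Background

In the absence of boundaries, the compressible Euler limit of the Boltzmann equation was proved by Nishida [19] for analytic data and by Caflisch [2] for smooth Euler flows. Lachowicz [17] included initial layers. Guo–Jang–Jiang [9] gave a proof by the $L^2$–$L^\infty$ method of Guo [7], under the condition $\max T<2\min T$ on the temperature.

A wall creates a viscous layer and a Knudsen layer, whose formal theory is presented in [23]. For specular reflection in a half-space, the resulting expansion was justified by Guo–Huang–Wang [8] for hard spheres and by Ouyang–Wang [20] for soft potentials. Jiang–Luo–Tang [13] treated other reflection laws in a half-space. In bounded domains, Duan–Liu [4] obtained a compressible Navier–Stokes approximation for diffuse reflection. Guo–Jung–Zhou [10] proved the incompressible Navier–Stokes–Fourier limit for the Maxwell condition.

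At a curved wall, transport differentiates the Knudsen layer in the velocity variable, and this derivative is in general unbounded near grazing velocities. For this reason Wu–Guo [25] and Wu [24] introduced a geometric correction. Huang–Ouyang–Wang [11] used it to justify the compressible Euler limit with specular reflection in the two-dimensional disk. Their theorem concerns hard spheres and assumes $\max T<2\min T$. Its remainder is $O(\varepsilon^5)$ in $L^2$ and $O(\varepsilon^2)$ in $L^\infty$. To our knowledge it is the only result on this limit with a curved specular wall.

The present paper extends that theorem to general domains in two and three dimensions and to hard and soft potentials. It also removes the temperature condition and improves the remainder.

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded $C^\infty$ domain. Put $r(x)=\operatorname{dist}(x,\partial\Omega)$, and let $n$ be a smooth vector field equal to $\nabla r$ in a collar of $\partial\Omega$. With $\mathcal D=\partial_t+v\cdot\nabla_x$ and $R_xv=v-2(v\cdot n)n$, we study
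$$
\mathcal DF=\varepsilon^{-2}Q(F,F),\qquad F(t,x,v)=F(t,x,R_xv)\quad\text{for }x\in\partial\Omega. \tag{1.1}
$$
We use the symmetric form $Q(F,G)=Q^+(F,G)-\frac12(\nu[F]G+\nu[G]F)$, where
$$
Q^+(F,G)=\frac12\iint B\,(F'G'_*+F'_*G')\,d\omega\,dv_*,\qquad \nu[F]=\iint BF_*\,d\omega\,dv_*.
$$
Here $\omega\in\mathbb S^{d-1}$, $v'=v-((v-v_*)\cdot\omega)\omega$ and $v'_*=v+v_*-v'$. The kernel is
$$
B=|v-v_*|^\gamma\, b\Big(\frac{|(v-v_*)\cdot\omega|}{|v-v_*|}\Big),\qquad -d<\gamma\le1,
$$
with $b$ continuous on $[0,1]$ and positive on $(0,1)$. Hard spheres are included.

The billiard flow in $\Omega$ is defined for all times for almost every $(x,v)$, and it preserves $|v|$ and Lebesgue measure [3, Chapter 6]. Solutions of (1.1) are understood in the mild sense along this flow.

### 1.2. Formal expansion

**1.2.1. The interior part.** For $U=(p,u,T)$ with $p,T>0$, put
$$
\rho=\frac pT,\qquad c=\frac{v-u}{\sqrt T},\qquad \mathsf M(c)=(2\pi)^{-d/2}e^{-|c|^2/2},\qquad M_U=\rho T^{-d/2}\mathsf M(c).
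$$
Throughout the paper, $U_0\in C^\infty([0,\tau]\times\overline\Omega)$ satisfies $p_0,T_0>0$ and solves the Euler system
$$
D_0\log\rho_0+\operatorname{div}u_0=0,\quad \rho_0D_0u_0+\nabla p_0=0,\quad \tfrac{d+2}2\rho_0D_0T_0=D_0p_0,\quad u_0\cdot n|_{\partial\Omega}=0, \tag{1.2}
$$
where $D_0=\partial_t+u_0\cdot\nabla$. See [21] for local existence. No smallness is assumed. We write $\mu=M_{U_0}$.

It is convenient to group the terms of the Hilbert expansion in Chapman–Enskog form:
$$
\mathbf F[U]=M_U+\sum_{j=1}^6\varepsilon^{2j}G_j[U]. \tag{1.3}
$$
The term $G_j$ contains $j$ space derivatives of $U$ and is defined in Section 2.2.

**1.2.2. The viscous layer.** A specular wall transmits no mass, tangential momentum or heat. To meet these conditions we take
$$
U^\varepsilon=U_0+\sum_{k=2}^6\varepsilon^kU_k(t,x)+\sum_{k=1}^6\varepsilon^k\bar U_k\Big(t,x,\frac{r}{\varepsilon}\Big). \tag{1.4}
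$$
The $U_k$ solve linearized Euler equations. The profiles $\bar U_k(t,x,y)$ decay rapidly in $y$ and are obtained from linear parabolic systems. Expanding $\mathbf F[U^\varepsilon]$ in $\varepsilon$ gives the usual interior and viscous terms.

**1.2.3. The Knudsen layer.** We shall see that $\mathbf F[U^\varepsilon]$ violates the specular condition only at order $\varepsilon^4$. The defect is removed by a half-line problem for $\mathsf L=-2Q(\mathsf M,\cdot)$. Let $\mathsf Rc=(-c_1,c_2,\dots,c_d)$ and
$$
\mathcal S=\{\Phi\in C^\infty(\mathbb R^d):\ |\partial^\alpha\Phi|\le C_{\alpha,\sigma}\mathsf M^\sigma\ \text{ for all }\alpha\text{ and all }\sigma<1\}.
$$

**Theorem 1.1.** *Let $h\in\mathcal S$ be odd in $c_1$, with $\int c_1(1,c,|c|^2)h\,dc=0$. There is a Lipschitz function $\phi$ on $[0,\infty)\times\mathbb R^d$ such that*
$$
c_1\partial_z\phi+\mathsf L\phi=0,\qquad \phi(0,c)-\phi(0,\mathsf Rc)=2h(c), \tag{1.5}
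$$
*and, for all $j\ge0$ and $\sigma<1$,*
$$
|\phi|+|\partial_z\phi|+|\nabla_c\phi|\le C_{j,\sigma}\langle z\rangle^{-j}\mathsf M^\sigma. \tag{1.6}
$$

Existence and decay for specular Knudsen layers are known [5, 15, 20]. What we add is the bound on the first derivatives up to the grazing set $z=c_1=0$.

### 1.3. Truncated expansion and main results

Let $U^\varepsilon$ be any family constructed in Proposition 3.3. Let $\hat F^\varepsilon$ be the corresponding Knudsen layer (5.1), which has width $\varepsilon^2$. Set
$$
F^\varepsilon_{\rm app}=\mathbf F[U^\varepsilon]+\varepsilon^4\hat F^\varepsilon. \tag{1.7}
$$
Fix any $q\in(\frac12,1)$ and $0<\beta<q/(2\max T_0)$. Define
$$
m=e^{-\beta|v|^2},\qquad \eta=\exp(-\varepsilon^{-1/4}),\qquad W=\mu^q+\eta m,
$$
$$
\|R\|_\varepsilon=\Big\|\frac{R}{\sqrt{\mu+\eta m}}\Big\|_{L^2}+\varepsilon^d\Big\|\frac RW\Big\|_{L^\infty}. \tag{1.8}
$$

**Theorem 1.2.** *There are $\varepsilon_0,\kappa_0,C>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, and suppose that $F^\varepsilon(0)\ge0$ and*
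$$
\mathfrak r:=\|F^\varepsilon(0)-F^\varepsilon_{\rm app}(0)\|_\varepsilon\le\kappa_0\varepsilon^{d+1}. \tag{1.9}
$$
*Then (1.1) has a solution $F^\varepsilon\ge0$ on $[0,\tau]$, unique among solutions bounded by a Gaussian in $v$. For $0\le t\le\tau$,*
$$
\|F^\varepsilon(t)-F^\varepsilon_{\rm app}(t)\|_\varepsilon\le C(\mathfrak r+\varepsilon^{11/2}), \tag{1.10}
$$
$$
\Big\|\frac{F^\varepsilon-\mu}{\sqrt{\mu+\eta m}}(t)\Big\|_{L^2}\le C\varepsilon^{3/2},\qquad \Big\|\frac{F^\varepsilon-\mu}{W}(t)\Big\|_{L^\infty}\le C\varepsilon. \tag{1.11}
$$
*The datum $F^\varepsilon(0)=\max\{F^\varepsilon_{\rm app}(0),0\}$ satisfies $\mathfrak r\le C\varepsilon^6$.*

Thus every smooth Euler flow in $\Omega$ is a limit of nonnegative Boltzmann solutions. As in [8, 11], the data in Theorem 1.2 are well prepared. For the following class of flows no preparation is needed.

**Theorem 1.3.** *Suppose that $U_0(0,\cdot)$ is locally constant near $\partial\Omega$. For small $\varepsilon$, problem (1.1) with $F^\varepsilon(0)=\mu(0)$ has a unique nonnegative solution on $[0,\tau]$ in the same class, and (1.11) holds. For a suitable choice of $U^\varepsilon$,*
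$$
\|F^\varepsilon(t)-F^\varepsilon_{\rm app}(t)\|_\varepsilon\le C\big(\varepsilon^{11/2}+\varepsilon^2\langle t/\varepsilon^2\rangle^{-2}\big).
$$

Here $\tau$ need not be small, so waves may reach the wall and be reflected. We do not treat unprepared data with nonzero gradients at the wall.

**Remark 1.4.** For $\mathfrak r=O(\varepsilon^{11/2})$, the $L^\infty$ remainder is $O(\varepsilon^{7/2})$ if $d=2$ and $O(\varepsilon^{5/2})$ if $d=3$. The $L^2$ remainder lies below the $L^2$ scale $\varepsilon^5$ of the Knudsen layer. Under the hypothesis $T_M<T_0<2T_M$ of [11], one may take $q$ close to $1$ and $\beta>1/(4T_M)$. The two weighted norms in (1.8) then dominate those of [11].

**Remark 1.5.** The rates in (1.11) are optimal. Suppose that $n\cdot\nabla T_0$, or the tangential part of $(\nabla u_0+\nabla u_0^\top)n$, is nonzero somewhere on $\partial\Omega$ at time $t$. The first step of Proposition 3.3 then gives $\partial_y\bar U_1|_{y=0}\not\equiv0$. Since $F^\varepsilon=M_{U_0+\varepsilon\bar U_1}+O(\varepsilon^2)$ in $L^2$, the $L^2$ norm of $F^\varepsilon-\mu$ over $\{r\le\varepsilon\}$ is at least a constant times $\varepsilon^{3/2}$. This implies both lower bounds.

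### 1.4. Key points of the proof

**1.4.1. The boundary layers.** The fluid problem is solved first, with no input from the Knudsen layer. Combining a Chapman–Enskog solution with boundary layers is familiar from formal work such as [1], and our viscous profiles are of the type used in [8, 12]. The flux conditions remove the boundary defect of $G_1$. Reflection symmetry removes the leading defect of $G_2$. One generation of Knudsen layers therefore suffices.

For Theorem 1.1 we reflect (1.5) to the whole line. Since $\mathsf Lh$ is odd, $\mathsf Lh/c_1$ is smooth. This allows us to lift the boundary data with an error that is Lipschitz across $z=0$. The resulting bound (1.6) turns all curvature terms into sources.

**1.4.2. The remainder.** We follow the $L^2$–$L^\infty$ scheme of [7, 9]. During a mean free time, a non-grazing particle is reflected at most once. This reduction is due to Guo–Jung–Zhou [10], and Lemma 5.3 proves the version we need.

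The weight $W$ removes the temperature condition. It follows the local Maxwellian for moderate velocities and is transported exactly for very large ones. Treating large velocities separately goes back to Caflisch [2]; see also [6]. A related weight, Gaussian on a ball with a polynomial tail, is used in [16] for very hard potentials in the whole space.

Section 2 reduces the construction to a fluid system, which is solved in Section 3. Theorem 1.1 is proved in Section 4, and Theorems 1.2 and 1.3 in Section 5. The Appendix contains the estimates on the collision operator.

**Notations.** We write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $B_N=\{|v|\le N\}$. Positive constants $C,\kappa$ are independent of $\varepsilon$. Exponents $\sigma,\sigma'$ lie in $(\frac12,1)$. The subscript "tan" denotes the component orthogonal to $n$. The smooth even cutoff $\chi$ equals $1$ on $[-\frac12,\frac12]$ and is supported in $[-1,1]$.

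## 2. Reformulation and boundary conditions

### 2.1. The linearized operator

For a Maxwellian $M$ write
$$
\mathcal LF=-2Q(M,F)=\nu F-\mathcal KF,\qquad \nu=\nu[M]\simeq\langle v\rangle^\gamma,\qquad \mathcal KF=2Q^+(M,F)-\nu[F]M.
$$
Let $\langle F,G\rangle=\int F\overline G M^{-1}dv$, $|F|_2^2=\langle F,F\rangle$ and $|F|_\nu^2=\langle\nu F,F\rangle$. Let $P$ be the orthogonal projection onto $\operatorname{span}\{1,v,|v|^2\}M$. Then $PQ=0$, the operator $\mathcal L$ is symmetric, and by [18]
$$
\langle\mathcal LF,F\rangle\ge\kappa|(I-P)F|_\nu^2. \tag{2.1}
$$
For $M=\mathsf M$ we write $\mathsf L,\mathsf K,\mathsf P$, and we put $\mathcal N=\operatorname{ran}\mathsf P$ and $\mathcal S^\perp=\mathcal S\cap\ker\mathsf P$. For $M=M_U$, scaling gives $\mathcal L[\Phi(c)]=\ell\,(\mathsf L\Phi)(c)$ with $\ell=\rho T^{\gamma/2}$.

The next two lemmas are proved in the Appendix. Related bounds for $\mathsf L^{-1}$ appear in [14, 20].

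**Lemma 2.1.** *Let $M$ and $\mathfrak m$ be Maxwellians with parameters in a compact set. The following estimates hold uniformly.*

*(i) If $|F|,|G|\le\mathfrak m$, then $|Q^+(F,G)|+|\nu[F]G|\le C\nu\mathfrak m$.*

*(ii) Suppose $M\le Ce^{-\kappa|v|^2}\mathfrak m$. For every $\delta>0$ there is $N$ such that*
$$
|\mathcal KF|\le\nu\mathfrak m\Big(\delta\|F/\mathfrak m\|_\infty+N\mathbf 1_{B_N}(v)\int_{B_N}|F|\Big). \tag{2.2}
$$

*(iii) One has*
$$
|\langle Q(A,F),G\rangle|\le C_\sigma\|A/M^\sigma\|_\infty|F|_\nu|G|_\nu. \tag{2.3}
$$

Since $Q$ commutes with translations, it obeys the Leibniz rule. By (i), it maps $\mathcal S\times\mathcal S$ into $\mathcal S$.

**Lemma 2.2.** *Let $a(c)=c_1$ or $a(c)=1$, and let $\xi\in\mathbb R$. Then $\mathsf B_\xi=i\xi a+\mathsf L+\mathsf P$ is a bijection of $\mathcal S$. Its inverse is smooth in $\xi$, and for $\sigma<\sigma'$*
$$
\|\mathsf M^{-\sigma}\partial_c^\alpha\partial_\xi^j\mathsf B_\xi^{-1}\Phi\|_\infty\le C\langle\xi\rangle^{|\alpha|}\max_{|\alpha'|\le|\alpha|}\|\mathsf M^{-\sigma'}\partial^{\alpha'}\Phi\|_\infty, \tag{2.4}
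$$
*with $C$ independent of $\xi$. In particular, $\mathsf L$ is a bijection of $\mathcal S^\perp$.*

Let $\mathcal N_0=\operatorname{span}\{c_2,\dots,c_d,|c|^2-d-2\}\mathsf M$. For $e\in\mathcal N_0$ one has $\mathsf P(c_1e)=0$. Hence, by (2.1),
$$
(e,e')\mapsto\langle\mathsf L^{-1}(c_1e),c_1e'\rangle\quad\text{is positive definite on }\mathcal N_0. \tag{2.5}
$$

### 2.2. The fluid system

A *monomial of weight $j$* is a smooth function of $U$ times a product of space derivatives of components of $U$, of total order $j$. Let $\mathcal S_0$ be the set of $\Phi\in\mathcal S$ whose $O(d)$-orbit spans a finite-dimensional space. It is stable under $\partial_c$, multiplication by $c_i$, $Q$, $\mathsf P$ and $\mathsf L^{-1}(I-\mathsf P)$. Let $\mathcal G_j$ consist of the finite sums of monomials of weight $j$ times functions $\Phi(c)$ with $\Phi\in\mathcal S_0$.

We write $G'V$ for the linearization of $G[U]$ in the direction $V$. Start from $G_0=M_U$, and note that $G_0'$ maps $\mathbb R^{d+2}$ bijectively onto $\operatorname{ran}P$. Define $V_j$ and $G_{j+1}$ recursively by
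$$
\begin{aligned}
G_0'V_j&=-P(v\cdot\nabla_xG_j),\qquad PG_{j+1}=0,\\
\mathcal LG_{j+1}&=-v\cdot\nabla_xG_j-\sum_{i+l=j}G_i'V_l+\sum_{i+l=j+1,\ i,l\ge1}Q(G_i,G_l).
\end{aligned} \tag{2.6}
$$
For $i\ge1$, the moments of $G_i$ against $1,v,|v|^2$ vanish identically in $U$, and so do those of $G_i'V_l$. The last right-hand side therefore lies in $\ker P$. By Lemma 2.2, $G_j\in\mathcal G_j$, and $V_j$ has weight $j+1$. Since the recursion has a unique solution, each $G_j$ commutes with Euclidean isometries. As usual,
$$
\mathcal LG_1=-\Big[\Big(c\otimes c-\frac{|c|^2}dI\Big):\nabla u+\frac{|c|^2-d-2}{2\sqrt T}\,c\cdot\nabla T\Big]M_U. \tag{2.7}
$$

Define the stress and the heat flux by
$$
\Pi=\int(v-u)\otimes(v-u)\,(\mathbf F-M_U)\,dv,\qquad J=\frac12\int|v-u|^2(v-u)\,\mathbf F\,dv.
$$
Their coefficients of $\varepsilon^{2j}$ have weight $j$. By (2.7), (2.1) and rotational symmetry, the coefficients of $\varepsilon^2$ are
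$$
-\lambda_1(T)\Big(\nabla u+\nabla u^\top-\frac2d\operatorname{div}u\,I\Big)\quad\text{and}\quad-\lambda_2(T)\nabla T,\qquad\lambda_1,\lambda_2>0.
$$
With $D_u=\partial_t+u\cdot\nabla$, define $\mathcal E[U]=(\mathcal E_\rho,\mathcal E_u,\mathcal E_T)$ by
$$
\begin{aligned}
\mathcal E_\rho&=D_u\log\rho+\operatorname{div}u,\\
\mathcal E_u&=\rho D_uu+\nabla p+\operatorname{div}\Pi,\\
\mathcal E_T&=\tfrac{d+2}2\rho D_uT-D_up+\Pi:\nabla u+\operatorname{div}J.
\end{aligned} \tag{2.8}
$$

**Lemma 2.3.** *There are a smooth matrix $\mathsf C(U)$ and $H_j\in\mathcal G_{j+1}$ such that, for every smooth $U$,*
$$
\mathcal D\mathbf F-\varepsilon^{-2}Q(\mathbf F,\mathbf F)=\mathbf F'\big(\mathsf C(U)\mathcal E[U]\big)+\sum_{j=6}^{12}\varepsilon^{2j}H_j. \tag{2.9}
$$

*Proof.* Let $V=\sum_{j\le6}\varepsilon^{2j}V_j$. The left side of (2.9) is the sum of $\mathbf F'(\partial_tU-V)$ and $\mathbf F'V+v\cdot\nabla_x\mathbf F-\varepsilon^{-2}Q(\mathbf F,\mathbf F)$. In the latter expression, the coefficient of $\varepsilon^{2j}$ belongs to $\mathcal G_{j+1}$, and it vanishes for $j\le5$ by (2.6).

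Also by (2.6), $\mathcal D\mathbf F$ and $G_0'(\partial_tU-V)$ have the same moments against $1,v,|v|^2$. The expressions (2.8) are the non-conservative form of these moments, obtained by multiplication with an invertible matrix depending on $U$. Hence $\partial_tU-V=\mathsf C(U)\mathcal E[U]$. ∎

### 2.3. Boundary conditions

Let $\mathcal I$ be the class of smooth functions of $(\varepsilon,t,x)$, for small $\varepsilon\ge0$. Let $\mathcal B$ be the class of functions $f(\varepsilon,t,x,r/\varepsilon)$, where $f(\varepsilon,t,x,y)$ is smooth, is supported in the collar, and decays rapidly in $y\ge0$ with all its derivatives.

Put $\mathcal A=\mathcal I+\mathcal B$. This algebra is stable under smooth functions, $\partial_t$ and $\varepsilon\nabla_x$, and it contains $\mathcal B$ as an ideal. The *symbol* of an element of $\mathcal B$ is $f(0,t,x,y)$ for $x\in\partial\Omega$. If the symbol vanishes, then $f=\varepsilon f_1+rf_2$. Since $r=\varepsilon y$, the element then lies in $\varepsilon\mathcal B$. On $\partial\Omega$, the notation $O(\varepsilon^k)$ means $\varepsilon^k$ times a smooth function of $(\varepsilon,t,x)$.

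We call $U$ *admissible* if
$$
U\in U_0+\varepsilon\mathcal B+\varepsilon^2\mathcal I,\qquad (u-u_0)\cdot n\in\varepsilon^2\mathcal A,\qquad u\cdot n|_{\partial\Omega}=0.
$$
Then $\nabla U\in\mathcal A$, so monomials of weight $j\ge1$ lie in $\varepsilon^{1-j}\mathcal A$. We shall impose
$$
(\Pi n)_{\tan}=O(\varepsilon^7),\qquad J\cdot n=O(\varepsilon^7)\qquad\text{on }\partial\Omega. \tag{2.10}
$$
A *frame* is a smooth orthogonal matrix $O(x)$ with first row $n(x)$, defined on a part of the collar.

**Lemma 2.4.** *Let $U$ be admissible and satisfy (2.10). Then on $\partial\Omega$*
$$
\tfrac12\big(\mathbf F(v)-\mathbf F(R_xv)\big)=\sum_i\big(\varepsilon^4a_i\,h_i(c^i)+\varepsilon^7a_i'\,w_i(c^i)\big),\qquad c^i=O_i(x)c. \tag{2.11}
$$
*The sum is finite, the $O_i$ are frames, and $a_i,a_i'\in\mathcal I$ are supported where $O_i$ is defined. The functions $h_i,w_i\in\mathcal S$ are odd in $c_1$ and independent of $(\varepsilon,t,x)$, and $\mathsf P(c_1h_i)=0$.*

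*Proof.* By a partition of unity we may work in one frame. We denote the rotated variable again by $c$. Since $u\cdot n=0$, the map $R_x$ acts as $\mathsf R$. The left side of (2.11), call it $\Phi$, takes values in a fixed finite-dimensional space of odd elements of $\mathcal S^\perp$.

By (2.7), the odd part of $G_1$ belongs to $\mathcal W=\mathsf L^{-1}(c_1\mathcal N_0)$. For $j\ge3$ we have $\varepsilon^{2j}G_j=O(\varepsilon^4)$.

Next consider $G_2$ at $x_0\in\partial\Omega$. Let $\bar U_1$ be the symbol of the layer part of $(U-U_0)/\varepsilon$. At $\varepsilon=0$, the value of $\varepsilon G_2[U](x_0)$ is $G_2[U^*](x_0)$, where
$$
U^*(x)=U_0(t,x_0)+\tfrac12\big((x-x_0)\cdot n(x_0)\big)^2\,\partial_y^2\bar U_1(t,x_0,0).
$$
Both $u_0$ and $\bar u_1$ are tangential at $x_0$. Thus $U^*$ is invariant under reflection in the tangent plane, and $G_2[U^*](x_0)$ is even in $c_1$. Consequently the odd part of $\varepsilon^4G_2[U]$ is $O(\varepsilon^4)$. We have shown that $\Phi\in\mathcal W+O(\varepsilon^4)$.

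By (2.5) there is a unique decomposition $\Phi=w+h$ with $w\in\mathcal W$ and $h\perp c_1\mathcal N_0$. The preceding argument gives $h=O(\varepsilon^4)$. The component $w$ is determined by the numbers $\langle\Phi,c_1e\rangle$, $e\in\mathcal N_0$. These are smooth combinations of $(\Pi n)_{\tan}$ and $J\cdot n$, so $w=O(\varepsilon^7)$.

Finally, $c_1h$ is orthogonal to $\mathcal N_0$ by construction, to $\mathsf M$ because $\mathsf Ph=0$, and to $c_1\mathsf M$ by parity. Expanding $h$ and $w$ in fixed bases and extending the coefficients gives (2.11). ∎

## 3. Linear hyperbolic and parabolic systems

### 3.1. The hyperbolic system

Let $\mathcal H$ be the linearization at $U_0$ of (2.8) with $\Pi=J=0$.

**Lemma 3.1.** *For smooth $f$ and $g$, the problem*
$$
\mathcal H\dot U=f,\qquad\dot u\cdot n|_{\partial\Omega}=g \tag{3.1}
$$
*has a solution in $C^\infty([0,\tau]\times\overline\Omega)$. Any smooth initial value that satisfies the compatibility conditions of all orders may be prescribed.*

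*Proof.* After subtracting a lifting we may assume $g=0$. In the unknowns $\dot p$, $\dot u$ and $\dot s=\frac{d+2}2\dot T/T_0-\dot p/p_0$, the principal part is
$$
\frac{d}{(d+2)p_0}D_0\dot p+\operatorname{div}\dot u,\qquad\rho_0D_0\dot u+\nabla\dot p,\qquad D_0\dot s.
$$
This system is symmetric hyperbolic. Its boundary matrix has constant rank two on $\partial\Omega$, and the condition $\dot u\cdot n=0$ is maximal nonnegative. For such problems with smooth coefficients and smooth compatible data, Secchi [22] gives a unique solution in the anisotropic spaces $H^k_*\subset H^{[k/2]}$ for every $k$. The solution is therefore smooth.

To obtain compatible data, extend the coefficients to $t\in[-1,\tau]$, keeping $p_0,T_0>0$ and $u_0\cdot n|_{\partial\Omega}=0$. Extend $f$ so that it vanishes near $t=-1$, and solve from zero data at $t=-1$. ∎

### 3.2. The parabolic system

The function $\varpi=u_0\cdot n/r$ is smooth in the collar. For $x\in\partial\Omega$ and $y\ge0$, we seek a tangential field $\bar u$ and a scalar $\bar T$ with
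$$
\begin{aligned}
&\rho_0\Big(D_0\bar u+\varpi y\partial_y\bar u+\bar u\cdot\nabla u_0-\frac{\bar T}{T_0}D_0u_0\Big)_{\tan}-\lambda_1\partial_y^2\bar u=f_1,\\
&\tfrac{d+2}2\rho_0\Big(D_0\bar T+\varpi y\partial_y\bar T+\bar u\cdot\nabla T_0-\frac{\bar T}{T_0}D_0T_0\Big)-\bar u\cdot\nabla p_0-\lambda_2\partial_y^2\bar T=f_2,\\
&\partial_y(\bar u,\bar T)|_{y=0}=g.
\end{aligned} \tag{3.2}
$$
Here $\lambda_i=\lambda_i(T_0)$.

**Lemma 3.2.** *Let $f_1,f_2,g$ be smooth, with $f_1,f_2$ and their derivatives rapidly decaying in $y$. Then (3.2) has a smooth solution on $[0,\tau]$ with the same decay. If the data vanish near $t=0$, the solution can be chosen to vanish there too.*

*Proof.* Extend the problem to $t\ge-1$ as above, and subtract $gye^{-y}$. Use Lagrangian coordinates $x_0$ for the flow of $u_0$ on $\partial\Omega$, with tangent bases transported in parallel along the flow. Rescale $y$ by $\exp\int\varpi\,dt$. The system becomes
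$$
\partial_tZ_i-\theta_i(t,x_0)\partial_y^2Z_i=f_i+\sum_jC_{ij}(t,x_0)Z_j,\qquad\partial_yZ|_{y=0}=0,
$$
with $\theta_i>0$ and with $x_0$ as a parameter.

In the time variable $\int_{-1}^t\theta_i$, the left side is $\theta_i$ times the Neumann heat operator. On functions vanishing near $t=-1$, the heat solution operator commutes with derivatives in this time variable and in $x_0$. It also preserves polynomial weights in $y$. Hence the inverse $\mathcal T_i$ of the left side satisfies
$$
N_l(\mathcal T_if)(t)\le C_l\int_{-1}^tN_l(f)\,dt',\qquad N_l(f)=\sum_{|\alpha|\le l}\sup_{x_0,y}\langle y\rangle^l|\partial_{t,x_0}^\alpha f|.
$$
Picard iteration therefore converges on $[-1,\tau]$ in every $N_l$. The $y$-derivatives are recovered from the equation and interpolation. ∎

### 3.3. Solution of the fluid system

**Proposition 3.3.** *There is an admissible $U^\varepsilon$ of the form (1.4) that satisfies (2.10) and $\mathcal E[U^\varepsilon]\in\varepsilon^6\mathcal A$. At each stage of its construction, any solutions of (3.1) and (3.2) with the regularity and decay stated above may be used.*

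*Proof.* We construct, for $k=1,\dots,6$, an admissible $U$ with
$$
\mathcal E[U]\in\varepsilon^{k+1}\mathcal I+\varepsilon^k\mathcal B,\qquad (\Pi n)_{\tan},\ J\cdot n=O(\varepsilon^{k+1})\ \text{ on }\partial\Omega. \tag{3.3}
$$
For $k=1$, take $U_0$. Assume (3.3) for some $k\le5$.

We use two facts. First, since $u\cdot n\in\varpi r+\varepsilon^2\mathcal A$ in the collar, $D_u$ preserves $\mathcal B$ and acts on symbols as $D_0+\varpi y\partial_y$. Second, adding an element of $\varepsilon^k\mathcal B$ to $U$ changes a monomial of weight $j$ by an element of $\varepsilon^{k-j}\mathcal B$. One more power of $\varepsilon$ is gained unless all $j$ derivatives fall on the added term. Profiles defined for $x\in\partial\Omega$ are extended constantly along normals and cut off inside the collar.

*Step 1.* Add $\varepsilon^k(0,\bar u,\bar T)$ with $\bar u\cdot n=0$. By these facts and the tangency of $\bar u$, the change in $\mathcal E$ lies in $\varepsilon^k\mathcal B$. The terms coming from $G_j$, $j\ge2$, contribute only to $\varepsilon^{k+1}\mathcal B$. The symbols of the changes in $\varepsilon^{-k}(\mathcal E_u)_{\tan}$ and $\varepsilon^{-k}\mathcal E_T$ are the left sides of (3.2). The boundary fluxes change by
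$$
-\varepsilon^{k+1}(\lambda_1\partial_y\bar u,\lambda_2\partial_y\bar T)|_{y=0}+O(\varepsilon^{k+2}).
$$
By Lemma 3.2 we can therefore make the fluxes $O(\varepsilon^{k+2})$ and move the layer parts of $(\mathcal E_u)_{\tan}$ and $\mathcal E_T$ into $\varepsilon^{k+1}\mathcal B$.

*Step 2.* Add $\varepsilon^{k+1}(\bar p,\bar wn,0)$. Modulo $\varepsilon^{k+1}\mathcal B$, this changes $\mathcal E$ by $\varepsilon^k(\partial_y\bar w,\partial_y\bar p\,n,0)$. The fluxes change by $O(\varepsilon^{k+2})$. Integrating from $y=\infty$, we choose $\bar w$ and $\bar p$ to cancel the two remaining symbols. Now $\mathcal E\in\varepsilon^{k+1}\mathcal A$.

*Step 3.* Add $\varepsilon^{k+1}U_{k+1}(t,x)$. Modulo $\varepsilon^{k+2}\mathcal I+\varepsilon^{k+1}\mathcal B$, this changes $\mathcal E$ by $\varepsilon^{k+1}\mathcal HU_{k+1}$. The fluxes change by $O(\varepsilon^{k+2})$. By Lemma 3.1 we can cancel the leading interior error while imposing $u_{k+1}\cdot n=-\bar w|_{y=0}$ on $\partial\Omega$.

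Since $k+1\ge2$, the new $U$ is admissible. It satisfies (3.3) with $k+1$ in place of $k$. ∎

## 4. Existence and regularity of the Knudsen layer

In this section we prove Theorem 1.1. Parity refers to $c_1$, and $\mathsf B_\xi$ is taken with $a=c_1$.

### 4.1. Reduction to the whole line

Since $\mathsf Lh\in\mathcal S$ is odd, $h_1=-\mathsf Lh/c_1$ is an even element of $\mathcal S$. For $z\ne0$ put
$$
\phi_0=\chi(z)\big(\operatorname{sgn}(z)h+|z|h_1\big).
$$
The terms $\operatorname{sgn}(z)\mathsf Lh$ and $\operatorname{sgn}(z)c_1h_1$ cancel in
$$
S:=-(c_1\partial_z+\mathsf L)\phi_0=-\chi'(z)c_1\big(\operatorname{sgn}(z)h+|z|h_1\big)-\chi(z)|z|\mathsf Lh_1. \tag{4.1}
$$
Thus $S$ is Lipschitz and compactly supported on $\mathbb R$, with values in $\mathcal S$, and $S(-z,\mathsf Rc)=S(z,c)$. Its Fourier transform $\hat S(\xi)$ and all $\xi$-derivatives are $O(\langle\xi\rangle^{-2})$ in $\mathcal S$. Integrating $\mathsf PS=-\partial_z\mathsf P(c_1\phi_0)$ over the two half-lines gives
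$$
\mathsf P\hat S(0)=2\mathsf P(c_1h)=0. \tag{4.2}
$$

It suffices to solve $(c_1\partial_z+\mathsf L)\psi=S$ on $\mathbb R$, with $\psi(-z,\mathsf Rc)=\psi(z,c)$ and the bounds (1.6). Indeed, $\psi(0,\cdot)$ is then even, and $\phi=\phi_0+\psi$ solves (1.5) on $z>0$.

### 4.2. Existence and spatial decay

*Step 1. The resolvent.* Let $\mathsf A_\xi=i\xi c_1+\mathsf L$, and let $\mathsf N_\xi=I-\mathsf P\mathsf B_\xi^{-1}$ act on $\mathcal N$. For $e\in\mathcal N$ put $g=\mathsf B_\xi^{-1}e$. Then $\operatorname{Re}\langle e,g\rangle=\langle\mathsf Lg,g\rangle+|\mathsf Pg|_2^2$, whence
$$
\operatorname{Re}\langle\mathsf N_\xi e,e\rangle=|e-\mathsf Pg|_2^2+\langle\mathsf Lg,g\rangle\ge\kappa|e-g|_\nu^2.
$$
Testing $\mathsf B_\xi(e-g)=i\xi c_1e$ against $c_1e$ gives $|\xi||e|_2\le C\langle\xi\rangle|e-g|_\nu$. For $\xi\neq0$ we conclude that $\|\mathsf N_\xi^{-1}\|\le C\langle\xi\rangle^2\xi^{-2}$, and that $\mathsf A_\xi$ is invertible on $\mathcal S$ with
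$$
\mathsf A_\xi^{-1}=\mathsf B_\xi^{-1}+\mathsf B_\xi^{-1}\mathsf N_\xi^{-1}\mathsf P\mathsf B_\xi^{-1}. \tag{4.3}
$$
By (2.4), all derivatives of $\mathsf N_\xi$ are bounded. Hence $\partial_\xi^j\mathsf N_\xi^{-1}$ is bounded for $|\xi|\ge1$ and is $O(|\xi|^{-2-2j})$ near $0$. Set $\hat\psi=\mathsf A_\xi^{-1}\hat S$.

*Step 2. Smoothness at $\xi=0$.* Call a smooth $\mathcal S$-valued function of $\xi$ *symmetric* if its $j$-th Taylor coefficient at $0$ has parity $(-1)^j$ for every $j$. The function $\hat S$ is symmetric, and $\mathsf A_\xi$ preserves this property. We claim that for every $k$ there is a symmetric polynomial $\Psi_k$ with
$$
\hat S-\mathsf A_\xi\Psi_k=O(\xi^k).
$$
Start from $\Psi_0=0$, and suppose that the error is $\xi^kS_k+O(\xi^{k+1})$. We first arrange that $\mathsf PS_k=0$.

- For $k=0$ this is (4.2).
- For odd $k$, $\mathsf PS_k$ is a multiple of $c_1\mathsf M$. It is removed by means of $\mathsf A_\xi(\xi^{k-1}\mathsf M)=i\xi^kc_1\mathsf M$.
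- For even $k\ge2$ we use, with $e\in\mathcal N_0$,
$$
\mathsf A_\xi\big(\xi^{k-2}e-i\xi^{k-1}\mathsf L^{-1}(c_1e)\big)=\xi^kc_1\mathsf L^{-1}(c_1e),\qquad\mathsf A_\xi(\xi^{k-1}c_1\mathsf M)=i\xi^kc_1^2\mathsf M.
$$
By (2.5), the first identity removes the $\mathcal N_0$-component of $\mathsf PS_k$. The second removes the rest, because $\mathsf P(c_1^2\mathsf M)$ spans the orthogonal complement of $\mathcal N_0$ in the even part of $\mathcal N$.

Once $\mathsf PS_k=0$, adding $\xi^k\mathsf L^{-1}S_k$ to the polynomial completes the induction.

Now $\hat\psi=\Psi_k+\mathsf A_\xi^{-1}(\hat S-\mathsf A_\xi\Psi_k)$ for every $k$, so $\hat\psi$ extends smoothly across $\xi=0$. Together with (2.4) and (4.3), this gives
$$
|\partial_\xi^j\hat\psi|\le C\langle\xi\rangle^{-2}\mathsf M^\sigma,\qquad|\partial_\xi^j\nabla_c\hat\psi|\le C\langle\xi\rangle^{-1}\mathsf M^\sigma.
$$
The inverse transform $\psi$ solves the equation. By uniqueness for $\mathsf A_\xi$, it is real and has the required symmetry. With $\|f\|_*^2=\int|f(z)|_\nu^2\,dz$, we have for all $j$
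$$
|\psi|\le C\langle z\rangle^{-j}\mathsf M^\sigma,\qquad\|\langle z\rangle^j\langle c\rangle^j\nabla_{z,c}\psi\|_*<\infty. \tag{4.4}
$$

### 4.3. The Lipschitz estimate

Let $f$ be a smooth solution of $(c_1\partial_z+\mathsf L)f=H$ on $\mathbb R$ with $f/\mathsf M^\sigma$ bounded. We claim that
$$
\|f/\mathsf M^\sigma\|_\infty\le C\big(\|H/(\nu\mathsf M^\sigma)\|_\infty+\|H\|_*+\|f\|_*\big). \tag{4.5}
$$
Integrating $c_1\partial_zf+\nu f=\mathsf Kf+H$ from $z=\mp\infty$ and using (2.2) with $\delta=\frac12$, we get
$$
\|f/\mathsf M^\sigma\|_\infty\le2\|H/(\nu\mathsf M^\sigma)\|_\infty+2N\sup_z\int_{B_N}|f|\,dc.
$$
The region $|c_1|\le\theta$ contributes at most $C\theta\|f/\mathsf M^\sigma\|_\infty$, which is absorbed for small $\theta$. On the rest of $B_N$, the $L^2_{z,c}$ norm of $\partial_zf=(H-\mathsf Lf)/c_1$ is at most $C(\|H\|_*+\|f\|_*)$ by (2.3). The embedding $H^1(\mathbb R)\subset L^\infty(\mathbb R)$ gives (4.5).

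Mollify $\psi$ and $S$ in $z$ by an approximate identity whose Fourier transform is smooth and compactly supported. The mollified functions are Schwartz in $z$ with values in $\mathcal S$. They satisfy (4.4) and $|\nabla_{z,c}S|\le C\langle z\rangle^{-j}\mathsf M^\sigma$ uniformly in the mollification. Moreover,
$$
\begin{aligned}
(c_1\partial_z+\mathsf L)(z^j\partial_z\psi)&=z^j\partial_zS+jc_1z^{j-1}\partial_z\psi,\\
(c_1\partial_z+\mathsf L)(z^j\partial_{c_i}\psi)&=z^j\big(\partial_{c_i}S-\delta_{1i}\partial_z\psi+2Q(\partial_{c_i}\mathsf M,\psi)\big)+jc_1z^{j-1}\partial_{c_i}\psi.
\end{aligned}
$$
Apply (4.5) to the first identity, by induction on $j$ and for all $\sigma$ at once. Then do the same for the second. The resulting bounds are uniform and pass to the limit. This proves (1.6) and Theorem 1.1. ∎

## 5. Construction of the expansion and remainder estimate

### 5.1. The approximate solution

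In this subsection $U=U^\varepsilon$ is given by Proposition 3.3, and $c$, $c^i$ and $\ell$ are formed with $U^\varepsilon(t,x)$. Let $\phi_i$ be the solution of Theorem 1.1 for the function $h_i$ in (2.11). Put
$$
z=\frac{\ell\,r}{\varepsilon^2\sqrt T},\qquad\hat F^\varepsilon=-\sum_ia_i\,\phi_i(z,c^i),\qquad F^b=-\sum_ia_i'\,w_i(c^i). \tag{5.1}
$$
We take $a_i$ and $a_i'$ supported in a fixed collar so thin that $n\cdot\nabla z>0$ there. Then $(x,v)\mapsto(z,c^i)$ is a submersion, and the chain rule for Lipschitz functions holds almost everywhere.

**Proposition 5.1.** *There is a Lipschitz function $F_a$ satisfying the specular condition with the following properties. Let $E=\mathcal DF_a-\varepsilon^{-2}Q(F_a,F_a)$. For each $\sigma<1$ and all small $\varepsilon$,*
$$
|F_a-F^\varepsilon_{\rm app}|\le C\varepsilon^6\mu^\sigma,\qquad|F_a-\mu|\le C\big(\varepsilon\langle r/\varepsilon\rangle^{-1}+\varepsilon^2\big)\mu^\sigma, \tag{5.2}
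$$
$$
|E|\le C\big(\varepsilon^4\mathbf 1_{r\le\varepsilon}+\varepsilon^5+\iota\big)\mu^\sigma,\qquad\Big|\int(1,v,|v|^2)E\,dv\Big|\le C\big(\varepsilon^5\mathbf 1_{r\le\varepsilon}+\varepsilon^6+\iota\big), \tag{5.3}
$$
*with $\iota=0$.*

The term $\iota$ will be needed in Section 5.3.

*Proof.* Since $U^\varepsilon=U_0+O(\varepsilon)$, we have $\mathsf M(c)^{\sigma'}\le C\mu^\sigma$ for $\sigma<\sigma'$ and small $\varepsilon$. By (2.9) and Proposition 3.3, the residual of $\mathbf F[U^\varepsilon]$ is $O(\varepsilon^6\mu^\sigma)$.

Let $\varphi(z,c)$ be evaluated at $(z,c^i)$. Since $v\cdot n=u\cdot n+\sqrt Tc^i_1$,
$$
\mathcal D\varphi=\frac{\ell}{\varepsilon^2}c_1\partial_z\varphi+\Big(\frac{u\cdot n}r+\mathcal D\log\frac{\ell}{\sqrt T}\Big)z\partial_z\varphi+\mathcal Dc^i\cdot\nabla_c\varphi. \tag{5.4}
$$
The factors in front of $z\partial_z\varphi$ and $\nabla_c\varphi$ are polynomials in $c^i$. By admissibility, their coefficients $g(t,x)$ satisfy
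$$
|g|+\varepsilon|\nabla_{t,x}g|\le C. \tag{5.5}
$$
Theorem 1.1 therefore gives a finite sum
$$
\mathcal D\hat F^\varepsilon-2\varepsilon^{-2}Q(M_{U},\hat F^\varepsilon)=\sum_lg_l\,\varphi_l(z,c^{i(l)}).
$$
The $g_l$ satisfy (5.5), and the $\varphi_l$ are fixed functions with $|\varphi_l|\le C\langle z\rangle^{-j}\mathsf M^{\sigma'}$ for all $j,\sigma'$.

We cancel the moments of this sum by an explicit corrector, a device taken from [8, 11]. The map $\mathsf Ge=\mathsf P(c_1^2e)$ is positive definite on $\mathcal N$. Set
$$
\Theta_l=c_1\mathsf G^{-1}\int_0^z\mathsf P\varphi_l\,dz',\qquad F^c=-\chi(r/\varepsilon)\sum_l\frac{g_l}{\ell}\,\Theta_l(z,c^{i(l)}).
$$
Then $\Theta_l(0,\cdot)=0$ and $\mathsf P(c_1\partial_z\Theta_l)=\mathsf P\varphi_l$. The functions $\Theta_l$, $z\partial_z\Theta_l$ and $\nabla_c\Theta_l$ are $O(\mathsf M^{\sigma'})$. By (5.4) and (5.5),
$$
\varepsilon^6\mathcal DF^c=-\varepsilon^4\chi(r/\varepsilon)\sum_lg_l\,c_1\partial_z\Theta_l+O(\varepsilon^5\mathbf 1_{r\le\varepsilon}\mu^\sigma).
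$$

Define
$$
F_a=\mathbf F[U^\varepsilon]+\varepsilon^4\hat F^\varepsilon+\varepsilon^6F^c+\varepsilon^7F^b.
$$
It is specular by (2.11) and (1.5), and (5.2) follows from its form.

The collision terms not yet accounted for have zero moments. Since $\mathbf F-M_U=O(\varepsilon^2\mu^{\sigma'})$, Lemma 2.1(i) bounds them by $C(\varepsilon^4\langle r/\varepsilon^2\rangle^{-2}+\varepsilon^4\mathbf 1_{r\le\varepsilon}+\varepsilon^5)\mu^\sigma$. The rest of $E$ equals
$$
\varepsilon^4\sum_lg_l\big(\varphi_l-\chi(r/\varepsilon)c_1\partial_z\Theta_l\big)+O\big((\varepsilon^5\mathbf 1_{r\le\varepsilon}+\varepsilon^6)\mu^\sigma\big).
$$
The first term has zero moments for $r\le\varepsilon/2$. For $r\ge\varepsilon/2$ we have $z\ge\kappa/\varepsilon$, so it is $O(\varepsilon^6\mu^\sigma)$. This proves (5.3). ∎

### 5.2. $L^2$–$L^\infty$ estimate of the remainder

From now on $\mathcal L,\mathcal K,\nu,P$ refer to $\mu$. In the estimates we use only the following properties of $F_a$: it is Lipschitz and specular, $|F_a-\mu|\le C\varepsilon\mu^q$, and (5.3) holds for some $\sigma>q$ with
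$$
\iota(t)=\varepsilon^4\langle t/\varepsilon^2\rangle^{-2}.
$$

Let $\Lambda=\varepsilon^{-1/10}$. Since $\mu^q\le Ce^{-\kappa|v|^2}m$, the weight has three properties for small $\varepsilon$.

**(W1)** *One has $|\mathcal DW|\le C\varepsilon^{-1}\nu W$.* Indeed, $|\mathcal DW|\le C\nu\langle v\rangle^6\mu^q$, which suffices for $|v|\le\varepsilon^{-1/6}$. For larger $|v|$, we have $\langle v\rangle^6\mu^q\le C\exp(-\kappa\varepsilon^{-1/3})m\le C\eta m$.

**(W2)** *Lemma 2.1(i) and (ii) hold with $W$ in place of $\mathfrak m$, uniformly in $\varepsilon$.* To see this, split $F=F\mu^q/W+F\eta m/W$ and apply the lemma with $\mu^q$ and with $m$. In (i), the mixed terms are at most $C\eta\nu m$. In (ii), use $m\le C_NW$ on $B_N$.

**(W3)** *On $B_\Lambda$ one has $\eta\le\varepsilon^{20}\mu$.* This holds because $\mu\ge\kappa\exp(-C\varepsilon^{-1/5})$ there.

Both $\mu$ and $W$ satisfy the specular condition. Let $F$ solve (1.1) on $[0,t_0]\subset[0,\tau]$ with
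$$
|F-\mu|\le\delta_0W, \tag{5.6}
$$
where $\delta_0$ is a small constant independent of $\varepsilon$. Put $R=F-F_a$, so that
$$
\mathcal DR=\varepsilon^{-2}Q(2F_a+R,R)-E. \tag{5.7}
$$
Let $\|\cdot\|$ and $\|\cdot\|_\nu$ be the $L^2_x$ norms of $|\cdot|_2$ and $|\cdot|_\nu$. Define
$$
f=\mathbf 1_{B_\Lambda}R,\qquad Y(t)=\sup_{s\le t}\|f(s)\|,\qquad A(t)=\sup_{s\le t}\|R(s)/W(s)\|_\infty\le2\delta_0.
$$

#### 5.2.1. $L^2$ estimate

**Lemma 5.2.** *For small $\delta_0$ and $\varepsilon$,*
$$
\frac d{dt}\|f\|^2\le C\big(1+\varepsilon^{-6}\iota+\varepsilon^{-2}A^2\big)\|f\|^2+C\big(\varepsilon^{11}+\varepsilon^6\iota\big). \tag{5.8}
$$

*Proof.* The cutoff $\mathbf 1_{B_\Lambda}$ is constant along trajectories. We differentiate $f^2/\mu$ along the measure-preserving flow and integrate. Write $f^\perp=(I-P)f$, and let the brackets include integration in $x$. Then
$$
\begin{aligned}
\frac12\frac d{dt}\|f\|^2+\frac{\langle\mathcal Lf,f\rangle}{\varepsilon^2}={}&\frac{\langle Q(2F_a-2\mu+f,f),f^\perp\rangle}{\varepsilon^2}+\frac{\langle Q(2F_a+R+f,R-f),f\rangle}{\varepsilon^2}\\
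&-\frac12\langle f\,\mathcal D\log\mu,f\rangle-\langle E,f\rangle.
\end{aligned}
$$
We bound the four terms on the right in turn.

By (W3), $|f|\le CA\mu^q$. So (2.3) bounds the first term by
$$
C\varepsilon^{-2}(\varepsilon+A)\big(\|f\|+\|f^\perp\|_\nu\big)\|f^\perp\|_\nu.
$$

For the second term, choose $q'\in(\frac12,q)$ with $\mu^{q'}\le Cm$. We have $|2F_a+R+f|\le CW$ and $|R-f|\le C(e^{-\kappa\Lambda^2}\mu^{q'}+\eta m)$. By Lemma 2.1(i), the collision term is at most $C\nu(e^{-\kappa\Lambda^2}\mu^{q'}+\eta m)$. On $B_\Lambda$ this is $O(\varepsilon^{20}\nu\mu^{q'})$, so the second term is at most $C\varepsilon^{18}\|f\|$.

Since $|\mathcal D\log\mu|\le C\langle v\rangle^3$ and $f=\mathbf 1_{B_\Lambda}(Pf+f^\perp)$, the third term is at most $C\|f\|^2+C\Lambda^6\|f^\perp\|_\nu^2$.

By (5.3), the fourth term is at most
$$
|\langle PE,f\rangle|+|\langle E,f^\perp\rangle|\le C(\varepsilon^{11/2}+\iota)\|f\|+C(\varepsilon^{9/2}+\iota)\|f^\perp\|_\nu.
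$$
Now (5.8) follows from (2.1) and Young's inequality, because $A\le2\delta_0$, $\Lambda^6\ll\varepsilon^{-2}$ and $\varepsilon^2\iota^2\le\varepsilon^6\iota$. ∎

#### 5.2.2. $L^\infty$ estimate

Let $X_s(x,v)$ be the position reached from $(x,v)$ by running the billiard flow backward for time $s$.

**Lemma 5.3.** *Given $N\ge1$ and $\theta\in(0,1)$, there is $s_0>0$ with the following property. For $x\in\Omega$ and $0<s\le s_0$, there is a set $Z\subset B_N$ with $|Z|\le CN^{d-1}\theta$ such that, for all measurable $\varphi\ge0$,*
$$
\int_{B_N\setminus Z}\varphi(X_s(x,v))\,dv\le Cs^{-d}\int_\Omega\varphi\,dx.
$$

*Proof.* Put $w=-v$. Without reflection, $X_s=x+sw$ and the bound is immediate. We may therefore assume $r(x)\le Ns$. Extend $r$ as a signed distance and let $Z=\{|v\cdot n(x)|<\theta\}$. Within distance $Ns$ of $x$, we have $n=n(x)+O(s)$. Here and below, implied constants depend on $N$ and $\theta$.

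For small $s_0$, the distance $r$ increases along the ray if $w\cdot n(x)\ge\theta$. If $w\cdot n(x)\le-\theta$, it decreases at rate at least $\theta/2$, and it increases after a reflection. Hence there is at most one reflection.

Suppose that a reflection occurs at $x_b=x+s_bw$, with normal $n_b$. With $\zeta=x+sw$,
$$
X_s=\zeta-2\big((\zeta-x_b)\cdot n_b\big)n_b.
$$
Let $\tilde w$ be another such velocity, and put $\Delta=|w-\tilde w|$. Transversality gives $|s_b-\tilde s_b|\le2s\Delta/\theta$. Therefore
$$
|x_b-\tilde x_b|+|n_b-\tilde n_b|=O(s\Delta),\qquad(x_b-\tilde x_b)\cdot n_b=O(|x_b-\tilde x_b|^2)=O(s^2\Delta).
$$
Since $|\tilde\zeta-\tilde x_b|\le Ns$, it follows that
$$
X_s-\tilde X_s=sR_{x_b}(w-\tilde w)+O(s^2\Delta).
$$
For small $s_0$, the map $w\mapsto X_s$ is thus injective on the reflected velocities, and its inverse has Lipschitz constant at most $2/s$. This gives the bound. ∎

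**Lemma 5.4.** *For small $\delta_0$ and $\varepsilon$,*
$$
A(t)\le C\big(A(0)+\varepsilon^6+\varepsilon^{-d}Y(t)\big). \tag{5.9}
$$

*Proof.* By (5.7), (5.3), (W1) and (W2), the function $h=R/W$ satisfies
$$
\mathcal Dh+\frac\nu{\varepsilon^2}h=\frac\nu{\varepsilon^2}\Big(\frac{\mathcal KR}{\nu W}+H\Big),\qquad|H|\le C(\varepsilon+\delta_0)A+C\varepsilon^6.
$$
Let $\Gamma=A(0)+\sup|H|$ and $\varrho_N=\int_{B_N}|R|\,dv$. Given $\delta$, take $N$ from (W2). For $t'\le t$, Duhamel's formula yields
$$
|h(t',x,v)|\le\Gamma+\delta A+N\int_0^{t'}k(s)\,\varrho_N\big(t'-s,X_s(x,v)\big)\,ds. \tag{5.10}
$$
Here $k(s)=\varepsilon^{-2}\nu\exp(-\varepsilon^{-2}\int_0^s\nu)$, with $\nu$ evaluated along the backward trajectory. In particular $\int k\le1$. The choice $\delta=\frac12$, with the corresponding $N=N_0$, gives
$$
A\le2\Gamma+2N_0\sup\varrho_{N_0}. \tag{5.11}
$$

Next we integrate (5.10), with a smaller $\delta$, over $v\in B_{N_0}$. On this ball, $k(s)\le C\varepsilon^{-2}e^{-\kappa s/\varepsilon^2}$. The times $s\notin[\theta\varepsilon^2,\varepsilon^2/\theta]$ contribute at most $C_\delta\theta A$.

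For the other times, Lemma 5.3 applies once $\varepsilon$ is small. The set $Z$ contributes at most $C_\delta\theta A$. On its complement we use the Cauchy–Schwarz inequality and Lemma 5.3 with $\varphi=\varrho_N^2$. Since $N\le\Lambda$, we have $\|\varrho_N\|_{L^2_x}\le CY$. Thus
$$
\sup\varrho_{N_0}\le C(\Gamma+\delta A)+C_\delta\theta A+C_{\delta,\theta}\,\varepsilon^{-d}Y.
$$
Insert this in (5.11), and choose first $\delta$ and then $\theta$ small. We obtain $A\le C(\Gamma+\varepsilon^{-d}Y)$, with $C$ independent of $\delta_0$. For small $\delta_0$ and $\varepsilon$ this is (5.9). ∎

#### 5.2.3. Proof of Theorem 1.2

*Step 1. Local existence and positivity.* Suppose that $F(t_0)\ge0$ and $|F(t_0)-\mu(t_0)|\le\delta_0W/4$. Consider the functions $F=\mu+g\ge0$ that satisfy (5.6) on $[t_0,t_0+t_*]$. Define $\tilde F=\mu+\tilde g$, with the given value at $t_0$, by
$$
\mathcal D\tilde F+\varepsilon^{-2}\nu[F]\tilde F=\varepsilon^{-2}Q^+(F,F).
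$$
Then $\tilde F\ge0$, and
$$
\mathcal D\tilde g+\varepsilon^{-2}\nu[F]\tilde g=\varepsilon^{-2}\big(\mathcal Kg+Q^+(g,g)\big)-\mathcal D\mu.
$$
By (W1) and (5.6), the damping coefficient in the equation for $\tilde g/W$ is at least $\nu/(2\varepsilon^2)$. By (W2), $|\mathcal Kg|\le(\nu/16+C)W\|g/W\|_\infty$. Hence
$$
\|\tilde g/W\|_\infty\le\frac{\delta_0}4+\Big(\frac18+C\delta_0+\frac{Ct_*}{\varepsilon^2}\Big)\|g/W\|_\infty+Ct_*.
$$
The same calculation applies to differences, with the extra source $\varepsilon^{-2}\nu[g_2-g_1]\tilde g_2$. It gives the Lipschitz constant $\frac18+C\delta_0+Ct_*\varepsilon^{-2}$. If $t_*$ is a small multiple of $\varepsilon^2$, the map is a contraction. Its fixed point is a nonnegative solution satisfying (5.6).

*Step 2. Continuation.* Since $A(0)\le C\varepsilon$, Step 1 applies at $t_0=0$. Consider any interval $[0,t_0]$ on which the solution satisfies (5.6). The function $Y$ is continuous, and $Y(0)\le C(\mathfrak r+\varepsilon^6)$ by (W3) and (5.2).

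As long as $Y\le\varepsilon^{d+1}$, estimate (5.9) gives $A\le C\varepsilon$. Since $\int\iota\,dt\le C\varepsilon^6$, Gronwall's inequality in (5.8) then yields
$$
Y\le C(\mathfrak r+\varepsilon^{11/2}).
$$
As $d+1\le4$, the right side is at most $\varepsilon^{d+1}/2$ for small $\kappa_0$ and $\varepsilon_0$. Therefore, on all of $[0,t_0]$,
$$
Y+\varepsilon^dA\le C(\mathfrak r+\varepsilon^{11/2}).
$$
In particular $|F-\mu|\le C\varepsilon W\le\delta_0W/4$. Step 1 extends the solution by $t_*$, and finitely many repetitions reach $\tau$.

Since $W^2/(\mu+\eta m)\le2\mu^{2q-1}+2\eta m$, the velocities outside $B_\Lambda$ contribute at most $\varepsilon^dA$ to the $L^2$ norm in (1.8). This proves (1.10), and (1.11) follows from (5.2).

*Step 3. Uniqueness.* Let two solutions with the same datum be bounded by $Ce^{-\beta'\langle v\rangle^2}$, and let $g$ be their difference. Put $m_t=e^{-(\beta'-\lambda t)\langle v\rangle^2}$ for $t\le\beta'/(2\lambda)$. Since $\int_0^t\langle v\rangle^\gamma m_s\,ds\le m_t/\lambda$, Lemma 2.1(i) gives
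$$
\sup_t\|g/m_t\|_\infty\le C(\lambda\varepsilon^2)^{-1}\sup_t\|g/m_t\|_\infty.
$$
For large $\lambda$ we get $g=0$ on this interval, and the argument can be iterated.

*Step 4. Nonnegative data.* By (5.2), $F^\varepsilon_{\rm app}$ can be negative only where $\mu^{1-\sigma}\le C\varepsilon$. At such points,
$$
|F^\varepsilon_{\rm app}|\le C\varepsilon\mu^\sigma\le C\varepsilon^{1+(\sigma-q)/(1-\sigma)}\mu^q.
$$
For $\sigma$ close to $1$ this is $O(\varepsilon^6\mu^q)$, which proves the last assertion. ∎

### 5.3. The initial layer and proof of Theorem 1.3

We add an initial layer in the manner of [17].

*Step 1. The homogeneous problem.* Let $\Phi\in\mathcal S^\perp$, and let $H:[0,\infty)\to\mathcal S^\perp$ be smooth and rapidly decreasing with all derivatives. We claim that
$$
\partial_sI+\mathsf LI=H,\qquad I(0)=\Phi \tag{5.12}
$$
has a solution of the same type as $H$.

By Borel's lemma we can subtract a compactly supported function whose Taylor series at $s=0$ is the formal solution. We may thus assume that $\Phi=0$ and that $H$ extends smoothly by zero to $s<0$. Lemma 2.2 with $a=1$ shows that $\hat I=\mathsf B_\xi^{-1}\hat H$ defines a Schwartz solution on $\mathbb R$ with values in $\mathcal S^\perp$. For $s<0$, the norm $|I(s)|_2$ is nonincreasing and tends to zero at $-\infty$. Hence $I(0)=0$.

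*Step 2. The layer.* Let $\mathcal L$, $P$, $\ell$ and $c$ refer to $\mu(0)$, and put $G_j^0=G_j[U_0(0)]$. For $j\ge1$, these functions are compactly supported in $x\in\Omega$. Define $I_1$ and $I_2$ by
$$
\begin{aligned}
&\partial_sI_1+\mathcal LI_1=0,&&I_1(0)=-G_1^0,\\
&\partial_sI_2+\mathcal LI_2=-v\cdot\nabla_xI_1+Q\big(2s\,\partial_t\mu(0)+2G_1^0+I_1,\,I_1\big),\qquad&&(I-P)I_2(0)=-G_2^0,
\end{aligned}
$$
together with $PI_2=\int_s^\infty P(v\cdot\nabla_xI_1)\,ds'$. By (5.12) and scaling, both are finite sums of terms $a(x)I(\ell(x)s,c)$. Here $a\in C_c^\infty(\Omega)$, and $I$ is rapidly decreasing with values in $\mathcal S$.

*Step 3. Choice of $U^\varepsilon$.* By finite speed of propagation, $U_0$ is locally constant near $\{0\}\times\partial\Omega$. Suppose this holds for the field $U$ at some stage of Proposition 3.3. Then the errors to be corrected vanish near $\{0\}\times\partial\Omega$, and we can take the next layer profiles to vanish for small $t$. Any initial value in $C_c^\infty(\Omega)$ is then compatible for (3.1), and the resulting solution vanishes near $\{0\}\times\partial\Omega$. So the property persists.

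We choose $U_k(0)=0$ for $k\in\{2,3,5,6\}$, and we define $U_4(0)$ by $G_0'U_4(0)=-PI_2(0)$. All boundary terms in $F_a$ vanish for small $t$. For $t\le\varepsilon$ and $s=t/\varepsilon^2$,
$$
F_a=\mu(0)+\varepsilon^2\big(s\,\partial_t\mu(0)+G_1^0\big)+O\big(\varepsilon^4\langle s\rangle^2\mu^\sigma\big). \tag{5.13}
$$

*Step 4. Conclusion.* Set
$$
\tilde F_a=F_a+\chi(t/\varepsilon)\big(\varepsilon^2I_1+\varepsilon^4I_2\big)(t/\varepsilon^2).
$$
This function is specular. By the choice of initial values, $\tilde F_a(0)=\mu(0)+O(\varepsilon^6\mu^\sigma)$.

By (5.13) and the equations for $I_1$ and $I_2$, the terms of order $1$ and $\varepsilon^2$ cancel in the added residual. The cutoff acts only for $s\ge1/(2\varepsilon)$. The added residual is therefore $O(\varepsilon^4\langle s\rangle^{-2}\mu^\sigma)$.

Thus $\tilde F_a$ has all the properties used in Section 5.2. Steps 1–3 of Section 5.2.3, applied with the datum $\mu(0)$, give a unique nonnegative solution with $\|F^\varepsilon-\tilde F_a\|_\varepsilon\le C\varepsilon^{11/2}$. Theorem 1.3 follows. ∎

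## 6. Appendix

### 6.1. Proof of Lemma 2.1

Part (i) follows from $\mathfrak m'\mathfrak m'_*=\mathfrak m\mathfrak m_*$ and $\nu[\mathfrak m]\le C\langle v\rangle^\gamma$.

For (ii), put $f=|F|/\mathfrak m$. The same identity gives
$$
\frac{|\mathcal KF|}{\nu\mathfrak m}\le C\iint\Big(e^{-\kappa|v'|^2}f'_*+e^{-\kappa|v'_*|^2}f'+e^{-\kappa|v|^2}f_*\Big)\frac{|v-v_*|^\gamma}{\langle v\rangle^\gamma}\,\mathfrak m_*\,d\omega\,dv_*.
$$
For large $L$, the region where $|v_*|>L$ or $|v-v_*|<1/L$ contributes at most $\frac\delta2\|f\|_\infty$, uniformly in $v$. On the rest, the factor after the bracket is bounded by $C_L$.

We have $|v'|\ge|v-(v\cdot\omega)\omega|$ and $|v'_*|\ge|v\cdot\omega|$. The $\omega$-integrals of the three exponentials therefore tend to zero as $|v|\to\infty$. This proves (2.2) for $|v|\ge N_1$, with $N_1$ large.

For $|v|\le N_1$, put $w=v_*-v$. Consider the images of the measure $\mathbf 1_{|w|\le L+N_1}\,dw\,d\omega$ under the three maps $w$, $(w\cdot\omega)\omega$ and $w-(w\cdot\omega)\omega$. Each image is finite, compactly supported and rotation invariant, with an absolutely continuous radial distribution. It therefore has an $L^1$ density, independent of $v$. Splitting each density into a bounded part and a part that is small in $L^1$ gives (2.2).

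For (iii), write $(A,F,G)=\sqrt M\,(a,f,g)$. Then
$$
|\langle Q(A,F),G\rangle|\le\iiint B\sqrt{M_*}\,|g|\,\big(|a'f'_*|+|a'_*f'|+|af_*|+|a_*f|\big).
$$
Use the Cauchy–Schwarz inequality and the pre-post collisional change of variables. The right side is at most $C|G|_\nu\big(\iiint B|a_*|^2|f|^2\big)^{1/2}$. Since $|a|\le\|A/M^\sigma\|_\infty M^{\sigma-1/2}$, this is (2.3). ∎

### 6.2. Proof of Lemma 2.2

For $\theta\in[0,1]$, let $\Psi\in\mathsf M^\sigma L^\infty$ solve
$$
\big(i\xi a+\nu+\theta(\mathsf P-\mathsf K)\big)\Psi=\Phi.
$$
The symmetric part of this operator is $(1-\theta)\nu+\theta(\mathsf L+\mathsf P)$. By (2.1), $|\Psi|_\nu\le C\|\Phi/(\nu\mathsf M^\sigma)\|_\infty$. Since $|i\xi a+\nu|\ge\nu$, estimate (2.2) with $\delta=\frac12$ then gives
$$
\|\Psi/\mathsf M^\sigma\|_\infty\le C\|\Phi/(\nu\mathsf M^\sigma)\|_\infty, \tag{6.1}
$$
uniformly in $\xi$ and $\theta$.

For $\theta=0$ the equation is solved by division. The operator $\mathsf P-\mathsf K$ is bounded from $\mathsf M^\sigma L^\infty$ to $\nu\mathsf M^\sigma L^\infty$. The method of continuity therefore gives unique solvability for $\theta=1$, with the bound (6.1).

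Formal differentiation gives
$$
\mathsf B_\xi\partial_i\Psi=\partial_i\Phi-i\xi(\partial_ia)\Psi+2Q(\partial_i\mathsf M,\Psi)+[\mathsf P,\partial_i]\Psi.
$$
The commutator has finite rank, takes values in $\mathcal S$, and involves only moments of $\Psi$. The identity is justified by applying (6.1) to difference quotients. Indeed, $Q$ commutes with translations, and bounded translations map $\mathsf M^{\sigma'}L^\infty$ into $\mathsf M^\sigma L^\infty$.

By induction on $l$, the operator $\mathsf B_\xi^{-1}$ is bounded uniformly in $\xi$ for the seminorms
$$
\max_{|\alpha|\le l}\langle\xi\rangle^{-|\alpha|}\|\mathsf M^{-\sigma}\partial^\alpha\Psi\|_\infty,
$$
with an arbitrarily small loss in $\sigma$. Multiplication by $a$ has the same property. The resolvent identity gives $\partial_\xi\mathsf B_\xi^{-1}=-i\mathsf B_\xi^{-1}a\mathsf B_\xi^{-1}$, and (2.4) follows by iteration. Finally, $\mathsf P\mathsf B_0=\mathsf P$, so $\mathsf B_0^{-1}$ inverts $\mathsf L$ on $\mathcal S^\perp$. ∎

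## References

[1] K. Aoki, C. Baranger, M. Hattori, S. Kosuge, G. Martalò, J. Mathiaud, L. Mieussens, Slip boundary conditions for the compressible Navier–Stokes equations, J. Stat. Phys. 169 (2017).

[2] R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, Comm. Pure Appl. Math. 33 (1980).

[3] I. P. Cornfeld, S. V. Fomin, Ya. G. Sinai, *Ergodic Theory*, Springer, 1982.

[4] R. Duan, S. Liu, Compressible Navier–Stokes approximation for the Boltzmann equation in bounded domains, arXiv:1806.09796.

[5] F. Golse, B. Perthame, C. Sulem, On a boundary layer problem for the nonlinear Boltzmann equation, Arch. Ration. Mech. Anal. 103 (1988).

[6] M. P. Gualdani, S. Mischler, C. Mouhot, Factorization of non-symmetric operators and exponential H-theorem, Mém. Soc. Math. Fr. 153 (2017).

[7] Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, Arch. Ration. Mech. Anal. 197 (2010).

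[8] Y. Guo, F. Huang, Y. Wang, Hilbert expansion of the Boltzmann equation with specular boundary condition in half-space, Arch. Ration. Mech. Anal. 241 (2021).

[9] Y. Guo, J. Jang, N. Jiang, Acoustic limit for the Boltzmann equation in optimal scaling, Comm. Pure Appl. Math. 63 (2010).

[10] Y. Guo, J. Jung, F. Zhou, Strong diffusive limit of the Boltzmann equation with Maxwell boundary condition, arXiv:1809.06763.

[11] F. Huang, J. Ouyang, Y. Wang, Hilbert expansion of the Boltzmann equation on a 2-dimensional disk with specular boundary condition, arXiv:2504.14932.

[12] D. Iftimie, F. Sueur, Viscous boundary layers for the Navier–Stokes equations with the Navier slip conditions, Arch. Ration. Mech. Anal. 199 (2011).

[13] N. Jiang, Y.-L. Luo, S. Tang, Compressible Euler limit from Boltzmann equation with Maxwell reflection boundary condition in half-space, arXiv:2101.11199; Compressible Euler limit from Boltzmann equation with complete diffusive boundary condition in half-space, Trans. Amer. Math. Soc. (2024).

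[14] N. Jiang, Y.-L. Luo, S. Tang, Grad–Caflisch type decay estimates of pseudo-inverse of linearized Boltzmann operator and application to Hilbert expansion of compressible Euler scaling, arXiv preprint.

[15] N. Jiang, Y.-L. Luo, Y. Wu, Knudsen boundary layer equations for full ranges of cutoff collision kernels: Maxwell reflection boundary with all accommodation coefficients in [0,1], arXiv:2407.02852.

[16] N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, On blow-up for the cut-off Boltzmann equation with very hard potentials, arXiv:2611.02970.

[17] M. Lachowicz, On the initial layer and the existence theorem for the nonlinear Boltzmann equation, Math. Methods Appl. Sci. 9 (1987).

[18] C. Mouhot, Explicit coercivity estimates for the linearized Boltzmann and Landau operators, Comm. Partial Differential Equations 31 (2006).

[19] T. Nishida, Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation, Comm. Math. Phys. 61 (1978).

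[20] J. Ouyang, Y. Wang, Hilbert expansion of Boltzmann equation with soft potentials and specular boundary condition in half-space, arXiv:2310.02337.

[21] S. Schochet, The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit, Comm. Math. Phys. 104 (1986).

[22] P. Secchi, The initial-boundary value problem for linear symmetric hyperbolic systems with characteristic boundary of constant multiplicity, Differential Integral Equations 9 (1996).

[23] Y. Sone, *Molecular Gas Dynamics: Theory, Techniques, and Applications*, Birkhäuser, 2007.

[24] L. Wu, Hydrodynamic limit with geometric correction of stationary Boltzmann equation, J. Differential Equations 260 (2016).

[25] L. Wu, Y. Guo, Geometric correction for diffusive expansion of steady neutron transport equation, Comm. Math. Phys. 336 (2015).
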